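\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\el}{EL}
\DeclareMathOperator{\hess}{Hess}

\begin{document}

\title[Convex hulls in Teichm\"uller space]{Convex hulls in Teichm\"uller space:\\ three points can span everything}
\author{Claude}
\date{Autonomous unpublished manuscript}

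\begin{abstract}
We show that the Teichm\"uller space of a surface of genus $g$ with $n$ marked points is the convex hull, for the Teichm\"uller metric, of three of its points whenever $3g-3+n\geq 6$. This answers a question of Masur. Finite sets with unbounded convex hull exist whenever $3g-3+n\geq 4$.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g$ with $n$ marked points, and let $\T$ be its Teichm\"uller space, of complex dimension
$$d=3g-3+n.$$
Any two points of $\T$ are joined by a unique geodesic for the Teichm\"uller metric. A set is \emph{convex} if it contains the geodesic between any two of its points. The \emph{convex hull} of a set is the smallest convex set containing it. We do not take closures.

If $d=1$, then $\T$ is a hyperbolic plane and bounded sets have bounded hulls. Chen, Chernov, Flores, Fortier Bourque, Lee and Yang \cite{Toy} proved the same for the Teichm\"uller spaces of the pentagon and of the punctured triangle, which they exhausted by compact convex polygons. Masur asked what happens in general. His question is recorded for compact sets in \cite{Toy} and for finite sets in \cite{FBR}. In \cite{LR} it takes its sharpest form: can the convex hull of three points be the entire space? We show that it can.

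\begin{thm}\label{thm:three}
If $d\geq 6$, then there are three points in $\T$ whose convex hull is $\T$.
\end{thm}

This covers all closed surfaces of genus at least $3$. With more points we reach two more dimensions.

\begin{thm}\label{thm:finite}
If $d\geq 5$, then $\T$ is the convex hull of a finite set. If $d=4$, then some finite subset of $\T$ has unbounded convex hull.
\end{thm}

\begin{cor}
If $d\geq 4$, then $\T$ is not a nested union of bounded convex sets. If $d\geq 5$, then every function $\T\to\RR$ which is convex along geodesics is constant.
\end{cor}
\begin{proof}
A finite set lies in one member of a nested union. A convex function is bounded above on the hull of a finite set, and a convex function bounded above on a line is constant.
\end{proof}

The three-point question remains open for the eleven surfaces with $2\leq d\leq 5$. We prove nothing when $d=2$ or $3$, nor about the spaces of polygons considered in \cite{Toy}.

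The closest earlier results concern balls. Lenzhen and Rafi \cite{LR} proved that balls are quasi-convex, so that one round of joining points by geodesics enlarges a ball by a bounded amount. Fortier Bourque and Rafi \cite{FBR} proved that some balls and horoballs are not convex. Our theorems say that such bounded failures of convexity can accumulate without end. In a different setting, Goodwin \cite{Goodwin} recently gave a Hadamard space in which three points have non-compact closed hull.

We work where all the curves of a pants decomposition are short. There $\T$ is coarsely a product of hyperbolic planes \cite{MinskyProduct}, but we need finer information, namely the acceleration of geodesics in plumbing coordinates. Section \ref{sec:thin} computes it up to a bounded error. Section \ref{sec:slow} computes it more precisely for a coordinate which moves very slowly. In Section \ref{sec:seeds} we use four curves to build compact sets without extreme points, called seeds, and we deduce that an open convex set containing a seed is unbounded. With a fifth curve, such a set spreads to all of $\T$ (Section \ref{sec:fill}). With a sixth, a seed fits in the hull of three points (Section \ref{sec:three}).

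\section{Preliminaries}\label{sec:prelim}

Unless stated otherwise, constants $C$ and implicit constants depend only on $S$.

\subsection{Teichm\"uller disks}

Let $q$ be a quadratic differential with natural coordinate $x+iy$. For $\gamma$ in the upper half-plane $\HH$, let $q_\gamma$ be the differential with natural coordinate $x+\gamma y$. The underlying surfaces form a holomorphic isometric copy of $(\HH,|d\gamma|/2\im\gamma)$ in $\T$. At $\gamma=i$, the vector $\partial/\partial\gamma$ has Beltrami coefficient $\frac i2\,\overline q/|q|$. Every geodesic lies in such a disk, and multiplying $q$ by a scalar does not change the disk.

Put
$$\Gamma(v)=-2iv^2/|v|,\qquad \Gamma(0)=0.$$
This map is Lipschitz, even and positively homogeneous. A unit speed geodesic of $\HH$ satisfies $\gamma''=\Gamma(\gamma')$.

\subsection{Convex sets}

\begin{lem}\label{lem:convex}
\begin{enumerate}[(a)]
\item The interior of a convex set is convex.
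\item The only open dense convex set is $\T$.
\item Let $\cC_m$ be convex sets. Suppose that each point of an open set $O$ is the limit of a sequence $p_m\in\cC_m$. Then each compact subset of $O$ lies in the interior of $\cC_m$ for all large $m$.
\end{enumerate}
\end{lem}
\begin{proof}
By Teichm\"uller's theorem, geodesic homotheties and the geodesic reflection about a point are homeomorphisms of $\T$. The former give (a). An open dense set meets its image under the latter, which gives (b).

In a holomorphic chart, geodesics have locally bounded acceleration, by Cauchy's estimates on Teichm\"uller disks. Take a regular simplex of small size $\rho$ centered at a point of $O$. Approximate its vertices by points of $\cC_m$ and cone these off one at a time with geodesics. This maps the simplex continuously into $\cC_m$, within $O(\rho^2)+o(1)$ of the inclusion. By degree, the image contains a fixed neighborhood of the center. This proves (c).
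\end{proof}

A smooth function $\Phi$ \emph{bends} at a point if $\Phi'=0$ and $\Phi''<0$ there along some geodesic.

\begin{lem}\label{lem:sweep}
Let $\Phi_t$, $0\leq t\leq1$, be a continuous family of smooth functions on an open subset of $\T$, with $\{(X,t):\Phi_t(X)\leq1\}$ compact. Suppose that $\Phi_t$ bends wherever $\Phi_t=1$. If an open convex set $\cC$ contains $\{\Phi_0\leq1\}$, then it contains $\{\Phi_1\leq1\}$.
\end{lem}
\begin{proof}
The set of $t$ with $\{\Phi_t\leq1\}\subset\cC$ is open by compactness. If $t$ is in its closure, then $\{\Phi_t<1\}\subset\cC$. Every point where $\Phi_t=1$ lies between two points where $\Phi_t<1$, so the set is also closed.
\end{proof}

\subsection{Plumbing coordinates}

Let $P$ be a pants decomposition. Realize each pair of pants as a thrice-punctured sphere, with fixed local coordinates at the punctures whose closed unit disks are disjoint. For $\tau\in\HH^P$, glue the two sides of each $e\in P$ by $zz'=t_e=e^{2\pi i\tau_e}$. Write $M_e=\im\tau_e$ and $z=e^{2\pi iu}$. The resulting surface contains the cylinder $\{0<\im u<M_e\}/\ZZ$, which we call the \emph{tube} $e$. Let
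$$\N_R=\{\tau: M_e\geq R\text{ for all }e\in P\}.$$

We use two facts from \cite{Masur76,HK}. First, the $t_e$ are local coordinates, at the surface pinched along $P$, on the augmented Teichm\"uller space modulo the Dehn twists about $P$. In particular $\tau$ is a holomorphic chart for $\T$ on $\N_R$ when $R$ is large, as we always assume. Second, near any nodal surface, the quadratic differentials with at most simple poles at the marked points, and at most double poles with matching residues at the nodes, form a vector bundle.

The dual graph of $P$ has a vertex for each pair of pants and an edge for each tube. Two tubes are \emph{adjacent} if they share a vertex. We call $P$ \emph{tree-like} if the only cycles of this graph are loops.

On the tube $e$ write $q=f(u)\,du^2$, and let $c_e(q)$ be the mean of $f$ on a horizontal circle. The following basis is essentially that of \cite{Masur76}.

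\begin{lem}\label{lem:dual}
There are integrable holomorphic quadratic differentials $\phi_e$ with $c_{e'}(\phi_e)=\delta_{ee'}$. They are bounded in the middle of each tube. Up to an error of bounded $L^1$ norm, $\phi_e$ equals $du^2$ on the tube $e$ and $0$ elsewhere. Moreover $d\tau_e(\mu)=-2i\int\mu\phi_e$, and the Teichm\"uller norm of a vector $v=(v_e)$ satisfies
\begin{equation}\label{eq:norm}
\max_e\frac{|v_e|}{2M_e+C}\leq\|v\|\leq\max_e\frac{|v_e|}{2M_e}.
\end{equation}
\end{lem}
\begin{proof}
Let $N(q)$ be the integral of $|q|$ outside the cylinders $1<\im u<M_e-1$. By Fourier expansion, $f-c_e(q)=O(N(q)e^{-2\pi\Delta})$ at distance $\Delta\geq1/2$ from the ends of the tube. We have $N(q)\leq C\max|c_e(q)|$, for otherwise a limit would be a non-zero integrable differential on a thrice-punctured sphere. So the $d$ functionals $c_e$ are independent, and their dual basis satisfies the estimates.

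The vector $v$ is represented by the Beltrami coefficient equal to $iv_e/2M_e$ on each tube and to $0$ elsewhere. This gives the formula for $d\tau_e$ and the upper bound. The lower bound follows from $\int|\phi_e|\leq M_e+C$.
\end{proof}

\subsection{Zones}

Let $q\neq0$. Cut each tube along the horizontal circles through the zeros of $q$. We call the pieces \emph{zones}. The \emph{index} of a zone is the winding number of $f$ around it. It decreases strictly from each zone to the next as we move away from the end $\im u=0$, and it changes sign when viewed from the other end. Thus a tube has at most one zone of index $0$, its \emph{flat zone}. Let $L_e$ be the height of this zone, or $0$ if there is none.

\begin{lem}\label{lem:zones}
Indices are bounded. In a zone of index $k$, at distance $\Delta\geq1$ from its boundary,
\begin{equation}\label{eq:zone}
f(u)=c\,e^{2\pi iku}\bigl(1+O(e^{-2\pi\Delta})\bigr)
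\end{equation}
for some $c\neq0$. If all $M_e\to\infty$, then on any pair of pants, or around any point of a tube, positive multiples of $q$ subconverge to a non-zero meromorphic differential.
\end{lem}
\begin{proof}
Use a smooth conformal metric which is $|du|$ on the tubes and fixed elsewhere, and let $U=\log|q|$ in this metric. The Laplacian of $U$ is a measure of bounded total variation. Pairing it with a truncation of $U$ gives
$$\int_{|U-a|<h}|\nabla U|^2\leq Ch\qquad(a\in\RR,\ h>0).$$
As in \cite{BG}, this bounds $\nabla U$ in $L^1$ on unit balls. Indeed, if $a$ is a median of $U$ on the ball, the Sobolev inequality bounds the area of $\{|U-a|\geq h\}$ by $Ch^{-3}$. Hence $\{|\nabla U|>h^2\}$ also has area at most $Ch^{-3}$.

The last assertion of the lemma follows from this bound. It also follows that the holomorphic function $f'/f$ is bounded on the part $\Delta\geq1/2$ of a zone. Its mean is $2\pi ik$, so $f'/f=2\pi ik+O(e^{-2\pi\Delta})$, which integrates to \eqref{eq:zone}. Every tube has a zone of height greater than $1$, and the number of zeros is bounded. Hence all indices are bounded.
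\end{proof}

\section{Geodesics in the thin part}\label{sec:thin}

The next statement is a version with additive errors of the decomposition into flat and expanding annuli due to Minsky and Rafi \cite{MinskyHarmonic,Rafi}.

\begin{prop}\label{prop:ode}
There is a constant $C_1$ such that every unit speed geodesic in $\N_R$ satisfies
$$|\tau_e''-\Gamma(\tau_e')|\leq C_1,\qquad |\tau_e'''|\leq C_1(1+|\tau_e'|),\qquad \bigl|\,|\tau_e'|-2L_e\bigr|\leq C_1.$$
\end{prop}
\begin{proof}
Let $F(\gamma)$ be the value of $\tau_e$ at $q_\gamma$. By Lemma \ref{lem:dual}, $F'(i)$ is the integral of $\overline f/|f|$ over the tube, up to $O(1)$. By \eqref{eq:zone}, the zones of non-zero index contribute $O(1)$. Therefore
\begin{equation}\label{eq:velocity}
F'(i)=L_e\,\overline c/|c|+O(1),
\end{equation}
where $c$ is the constant of the flat zone. This proves the third inequality.

Let $m\geq0$ be the modulus of the maximal flat cylinder of $q$ homotopic to $e$. We claim that $m=L_e+O(1)$. On the flat zone, the natural coordinate is $w(u+O(e^{-2\pi\Delta}))$, where the period $w$ satisfies $w^2=c(1+O(e^{-\pi L_e}))$. Hence $m\geq L_e-C$. Conversely, the ends of the tube lie in the thick part, so the tube fills the annular cover associated with $e$ up to annuli of bounded modulus. An essential annulus in a cylinder contains a straight one of the same modulus up to $O(1)$. So the flat cylinder contains a straight piece of the tube of height $m-O(1)$, and this piece lies in the flat zone.

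Rotate $q$ so that the flat cylinder, if there is one, is horizontal. In $q_\gamma$ it has modulus $m\im\gamma$. Applying \eqref{eq:velocity} to each $q_\gamma$ gives $F'=m+O(1)$ on a fixed neighborhood of $i$. By Cauchy's estimates, $F''$ and $F'''$ are bounded. Thus the first three derivatives of $\tau_e$ along the geodesic agree with those of $m\gamma$ up to $O(1)$. Since $\gamma''=\Gamma(\gamma')$, the result follows.
\end{proof}

For a curve $\alpha$, the \emph{$\alpha$-ray} from a point is the ray which lengthens the cylinder of the Jenkins--Strebel differential with single core curve $\alpha$. These rays were studied in \cite{Masur75}.

\begin{lem}\label{lem:ray}
Let $\alpha\in P$. Along the $\alpha$-ray from a point of $\N_R$, the coordinate $M_\alpha$ increases to infinity. The total change in $\re\tau_\alpha$ and in $\tau_e$, $e\neq\alpha$, tends to $0$ as $R\to\infty$.
\end{lem}
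\begin{proof}
The cylinder has maximal modulus in its homotopy class, so its modulus $m$ and the height $L_\alpha$ are $M_\alpha+O(1)$. Let $\zeta$ be its flat coordinate of period $1$. The cylinder has full measure, so Lemma \ref{lem:dual} gives $\tau_e'=2im\oint_\alpha\phi_e/d\zeta$. In the middle of the tube, $d\zeta/du=1+O(e^{-\pi M_\alpha})$. Hence $\tau_e'=2im(\delta_{e\alpha}+O(e^{-\pi M_\alpha}))$, and we integrate.
\end{proof}

\section{Slow tubes}\label{sec:slow}

Proposition \ref{prop:ode} says little about a coordinate with small velocity. We now show that its acceleration is close to a complex multiple of its velocity. The reason is that a meromorphic differential whose periods are all real, such as one of Strebel's \cite{Strebel}, is not moved by the deformation $q\mapsto q_\gamma$. Nearby differentials move almost linearly in $\gamma$.

\subsection{A model}

Fix $\lambda\in\CC\setminus\{1\}$ and consider
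\begin{equation}\label{eq:model}
q=\frac{A\,(z-a)}{z(z-1)(1-\lambda z)}\,dz^2,
\end{equation}
where $a\in\CC$, and where $A=\lambda$ if $\lambda\neq0$ while $|A|=1$ if $\lambda=0$. The points $0$, $1$, $1/\lambda$ and $\infty$ are marked. If $\lambda\neq0$, then $\infty$ is a double pole with real period. If $\lambda=0$, it is a triple pole.

Uniformize $q_\gamma$ so as to fix $0$, $1$ and $\infty$. It has the form \eqref{eq:model} with parameters $(\lambda_\gamma,a_\gamma,A_\gamma)$. By the Ahlfors--Bers theorem, these are holomorphic in $\gamma$ and continuous in $(a,A)$. Put
$$\Lambda(\gamma)=\log(A_\gamma/A).$$
Real periods do not change, so $\lambda_\gamma=\lambda e^{\Lambda(\gamma)}$.

\begin{lem}\label{lem:model}
For $a$ in a bounded set, $\Lambda''(i)=o(\Lambda'(i))$ as $\Lambda'(i)\to0$. If $\lambda\neq0$, then $\Lambda'(i)$ takes all sufficiently small values as $a$ ranges over a suitable bounded set.
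\end{lem}
\begin{proof}
For the first claim we may assume, by continuity, that $a$ is not a marked point. On the elliptic curve $y^2=z(z-1)(z-a)(1-\lambda z)$, put $\eta=dz/y$ and $\omega=\sqrt q=\sqrt A\,(z-a)\eta$. We omit the subscripts $\gamma$. Differentiating at fixed $z$ gives
\begin{equation}\label{eq:variation}
\partial_\gamma\omega=\frac{\Lambda'}2\,\frac{\omega}{1-\lambda z}-\frac{a'\sqrt A}{2}\,\eta.
\end{equation}
Choose a symplectic basis of cycles, and let $\eta_1,\eta_2$ be the periods of $\eta$. The periods $p_1,p_2$ of $\partial_\gamma\omega$ are real and independent of $\gamma$, being the imaginary parts of the initial periods of $\omega$. The form $\omega/(1-\lambda z)$ has a single double pole, over $1/\lambda$. A residue computation there shows that its bilinear pairing with $\eta$ is $\pm8\pi i\sqrt A/(1-\lambda)$, also when $\lambda=0$. Therefore
$$\Lambda'=\kappa\,(p_2-Tp_1),\qquad T=\frac{\eta_2}{\eta_1}\in\HH,\qquad \kappa=\pm\frac{(1-\lambda)\eta_1}{4\pi i\sqrt A}.$$
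Since $|p_1|\im T\leq|p_2-Tp_1|$, we get
\begin{equation}\label{eq:compare}
\left|\frac{\Lambda'(\gamma)}{\kappa(\gamma)}-\frac{\Lambda'(i)}{\kappa(i)}\right|\leq\frac{|T(\gamma)-T(i)|}{\im T(i)}\left|\frac{\Lambda'(i)}{\kappa(i)}\right|.
\end{equation}

Take a convergent sequence of parameters $(a,A)$ with $\Lambda'(i)\to0$, and let $\gamma$ range over a small disk about $i$.

Suppose that the limit of $a$ is not marked. Then $p_1,p_2\to0$. In the limit $\Lambda'\equiv0$, and $a'\equiv0$ by \eqref{eq:variation}. So $\kappa$ and $T$ converge to constants.

Suppose instead that $a$ tends to a marked point $b$. Let the first cycle encircle $a$ and $b$. Then $\eta_1$ is a non-vanishing holomorphic function of $(\lambda,a)$, and $T=\frac1{\pi i}\log(a-b)+O(1)$. The first period of $\omega$ is $\sqrt A\,(a-b)$ times a non-vanishing holomorphic function. This period has the form $x+\gamma p_1$ with $x$ real, so its logarithm varies by $O(1)$ on our disk. Thus $T(\gamma)-T(i)=O(1)$ while $\im T(i)\to\infty$. By \eqref{eq:compare}, $\Lambda'\to0$ uniformly, and $\kappa$ again converges to a non-zero constant.

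In both cases \eqref{eq:compare} gives $\Lambda'(\gamma)-\Lambda'(i)=o(\Lambda'(i))$. Cauchy's estimate proves the first claim.

If $\lambda\neq0$, then $\Lambda'(i)$ is a fixed non-zero multiple of
$$\int_\CC\frac{\overline{z-a}}{|z-a|}\,\frac{|dz|^2}{|z(z-1)(1-\lambda z)|}.$$
This is continuous in $a$ and asymptotic to a non-zero multiple of $\overline a/|a|$ at infinity. The second claim follows by degree.
\end{proof}

\subsection{The acceleration of a slow tube}

Let $e_0$ and $j$ be distinct tubes, and let $v$ be a unit tangent vector at a point of $\N_{R_0}$. Put $\ell_e=M_e-|v_e|/2$. We consider the following conditions:
\begin{enumerate}[(S1)]
\item $\delta/2\leq|v_{e_0}|\leq2\delta$;
\item $|v_e|\geq R_0$ and $\ell_e\geq R_0$ for $e\neq e_0,j$;
\item $|\sum_{e\neq j}\epsilon_e\ell_e|\geq R_0$ whenever the $\epsilon_e\in\{0,\pm1\}$ are not all zero;
\item $P$ is tree-like, or the $v_e$ with $e\neq e_0$ all have the same argument.
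\end{enumerate}
If $P$ is tree-like, let $e'$ be the tube following $e_0$ on the path from $e_0$ to $j$. Otherwise let $e'$ be any tube other than $e_0$. Put $\xi=v_{e'}/|v_{e'}|$.

\begin{prop}\label{prop:slow}
Let $\eps>0$. If $\delta$ is small in terms of $\eps$, and $R_0$ is large in terms of $\eps$ and $\delta$, then under (S1)--(S4) the geodesic tangent to $v$ satisfies
$$|\tau_{e_0}''+2i\xi\,v_{e_0}|\leq\eps\delta.$$
\end{prop}
\begin{proof}
Consider a sequence of examples with $R_0\to\infty$, and let $q$ be the differential of the geodesic. We pass to subsequences freely. A zone is \emph{long} if its height tends to infinity.

By \eqref{eq:norm} we have $\ell_j=O(1)$. By Proposition \ref{prop:ode}, the flat zone of $j$ fills its tube up to $O(1)$. The flat zone of $e_0$ has height $O(1)$. Every other tube has a long flat zone, whose complement has height $\ell_e+O(1)$.

\emph{Step 1: limits on pairs of pants.} On each pair of pants $V$, a multiple $e^{-h(V)}q$ converges to some $q_V\neq0$. Its three orders at the punctures add up to at most $-4$. At a marked point the order is at least $-1$. At the end of a tube it is $k-2$, where $k$ is the index of the first long zone seen from that end. So the order is at least $-2$ if the tube is not $e_0$, and it differs from $-2$ if the tube is $e_0$.

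Say that an end of a tube \emph{feeds} $V$ if the order there is at most $-2$. Every $V$ is fed. If $V$ is fed only once, by a tube other than $e_0$, then its orders are $(-2,-1,-1)$.

The tube $j$ feeds at both ends, and the values of $h$ at these ends differ by $O(1)$. Suppose that $e\neq j$ feeds $V$ and has its other end on $V'$. Seen from $V'$, all long zones of $e$ other than the flat one have positive index. Hence $e$ does not feed at its other end, and
\begin{equation}\label{eq:height}
h(V')-h(V)\geq2\pi\ell_e-O(1).
\end{equation}
If $q_{V'}$ has a simple pole at that end, these indices equal $1$, and \eqref{eq:height} is an equality up to $O(1)$. By \eqref{eq:height}, following feeding tubes upward always leads to $j$, and no other tube feeds the pants at the ends of $j$.

\emph{Step 2: a pair of pants at an end of $e_0$ is fed only once, unless $j$ is a loop attached to it.} Suppose not. Among the pants reached upward from the ends of $e_0$, take a highest one $V$ which is fed twice and does not carry $j$ as a loop. Follow two feeding paths upward from $V$ until they meet or reach the ends of $j$. If $j$ is a loop, they meet before reaching it.

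The tube $e_0$ can occur on these paths only as a first step, since we reached $V$ by going upward from its ends. So all pants above $V$ on the paths have orders $(-2,-1,-1)$, and \eqref{eq:height} is an equality at every step. The two paths have no common tube, and their sums of $\ell_e$ agree up to $O(1)$. This contradicts (S3).

\emph{Step 3: three pictures.} Rotate $q$ so that the flat cylinder of $e'$ is horizontal. By \eqref{eq:velocity}, our geodesic is $s\mapsto q_{\gamma(s)}$ with $\gamma'(0)=2\xi+o(1)$. By (S4) and \eqref{eq:velocity}, the double poles on the pants at the ends of $e_0$ have real periods. There are three possibilities.

(i) The tube $e_0$ feeds $V$, and its other end $V'$ does not carry $j$ as a loop. Then $V'$ has orders $(-2,-1,-1)$, and $e_0$ has a single long zone, of index $1$. So $q_V$ has a triple pole there and at most simple poles elsewhere. It is the model \eqref{eq:model} with $\lambda=0$.

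(ii) The tube $e_0$ feeds at neither end. Then it does not separate the graph, so neither end carries $j$ as a loop, and both ends are simple poles. The index drops from $1$ to $-1$ across two zeros, which are far from the ends and a bounded distance apart. Around them, $q$ converges after scaling to $A(z+b+1/z)\,dz^2/z^2$. Up to an affine change of variable, this is the pullback of the model with $\lambda=0$ by $z+1/z$.

(iii) The tube $e_0$ feeds $V$, and $V'$ carries $j$ as a loop. The two residues at $j$ agree, so $q_{V'}=c\,dz^2/z^2$, and the first long zone of $e_0$ has index $2$. On the handle cut off by this zone, $q$ has no zeros and $\sqrt q$ is single-valued. By Stokes' theorem, $\sqrt q$ has period zero around the zone. The index cannot drop to $1$ in a further long zone, because the limit $(z^2+bz)\,dz^2/z^2$ around the intervening zero would have non-zero period. So $q_V$ has a pole of order $4$ with zero period. Putting this pole at $\infty$ and the other punctures at $\pm1$, we get $q_V=A(z^2-a)\,dz^2/(z^2-1)$. This is the pullback of the model with $\lambda=0$ by $z^2$.

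In each case the parameter $a$ of the model is $O(1)$. Otherwise $e_0$ would have a flat zone of large height.

\emph{Step 4: deformation.} For $\gamma$ near $i$, the maps from $q$ to $q_\gamma$ are uniformly quasiconformal, and they preserve zeros and indices. So $q_\gamma$, scaled by the same factors, converges on each of the above pieces to the deformation of the limit of $q$. The pants with double poles do not change, since their differentials are determined by their real periods. The leading coefficient of the remaining piece is multiplied by $e^{\Lambda(\gamma)}$.

By \eqref{eq:zone}, that coefficient is asymptotically a multiple of $t_{e_0}$, $t_{e_0}^{1/2}$ or $t_{e_0}^2$ in the three respective cases, with a factor independent of $\gamma$. Writing $F(\gamma)$ for $\tau_{e_0}$, we conclude that $2\pi i(F(\gamma)-F(i))$ converges to $\Lambda$, $2\Lambda$ or $\Lambda/2$. Finally, at $s=0$,
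$$v_{e_0}=F'\gamma',\qquad \tau_{e_0}''=-i\gamma'\,v_{e_0}+F''\gamma'^{\,2}.$$
Since $|F'(i)|\leq\delta$, Lemma \ref{lem:model} completes the proof.
\end{proof}

\section{Sets without extreme points}\label{sec:seeds}

\subsection{Admissible functions}

Let $\theta>0$ be small, let $K$ be large, let $R\geq K/\theta$, and put $\eta=4K/R^2$. Let $f$ be a smooth real function near a point $\tau\in\CC$ with $M=\im\tau\geq R$. Write $G=|\nabla f(\tau)|$. The second derivative of $f$ along a path with velocity $v$ and acceleration $b$ is
$$Q(v,b)=\hess f(v,v)+df(b).$$

We call $f$ \emph{admissible} at $\tau$ if there are $u\in\CC$ and $B\geq0$ with the following two properties, where $A=|df(u)|$. First,
\begin{equation}\label{eq:adm1}
|u|\leq2M,\qquad A\leq B,\qquad G\leq B/K+\eta,\qquad \|\hess f\|\leq C_2(G+\eta).
\end{equation}
Second, if $v=\sigma u$ with $\sigma$ real and $|\sigma|\leq1+\theta^2$, and if $|b-\Gamma(v)|\leq C_1+\theta^2|v|$, then
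\begin{equation}\label{eq:adm2}
Q(v,b)\leq-|\sigma|(1-|\sigma|)_+\,B+C_2\bigl(\theta^2|\sigma|A+G+\eta\bigr).
\end{equation}
Here $C_2$ is a large constant depending only on $C_1$. We call $f$ \emph{active} if moreover $|u|=2M$ and $|\re u|\geq\theta|u|$. The zero function is admissible with $B=0$ and any $|u|\leq 2M$.

\begin{lem}\label{lem:examples}
\begin{enumerate}[(a)]
\item The function $|\tau-o|^2/R^2$ is admissible where $|\tau-o|\leq2R$.
\item If $D$ is large in terms of $\theta$, $K$ and $R$, then
$$f_D(\tau)=(3R/M)^{\theta^2}+\exp\bigl(|\tau+i\theta D|-D\bigr)$$
is active where $|\tau+i\theta D|\leq D$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Let $\rho=|\tau-o|$, so that $G=2\rho/R^2$. Choose $u$ of length $\rho/2$ with $\Gamma(u)$ pointing from $\tau$ toward $o$, and put $B=G|u|$. Then
$$Q\leq2|v|^2/R^2+G(-2|v|+\theta^2|v|+C_1)\leq-|\sigma|B+C_1G.$$
If $|u|\geq K$ then $G\leq B/K$, and otherwise $G\leq\eta$. The other conditions are clear.

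(b) Put $r=|\tau+i\theta D|$, $H=e^{r-D}$ and $W=\theta^2(3R/M)^{\theta^2}$. Let $\nu$ be a unit complex number, let $t=\im\nu$, and take $u=2iM\nu$. Then $\Gamma(v)=2i\nu^2|v|$. Its imaginary part is $2|v|(1-2t^2)$, and its component along $\nu$ is $-2t|v|$.

If $\theta\leq t\leq4\theta$, the first summand of $f_D$ has $A=2W\sqrt{1-t^2}$ and
$$Q\leq-4|\sigma|(1-|\sigma|)W+O(\theta^2|\sigma|W)+C_1W/M.$$
If $\nu=(\tau+i\theta D)/r$, then $t\geq\theta+M/r$. The second summand then has $A=0$ and
$$Q\leq H\bigl(|v|^2/r-2t|v|+\theta^2|v|+C_1\bigr)\leq-2\theta|\sigma|MH+C_1H.$$

Suppose that $r\geq D/2$ and $M\leq\theta D$. Then $\nu=(\tau+i\theta D)/r$ has $\theta\leq t\leq4\theta$, so both estimates apply. The two gradients are nearly orthogonal, so $G$ lies between $\frac12(W/M+H)$ and $W/M+H$. All conditions hold with $B=4W+2\theta MH$.

If $r\geq D/2$ and $M>\theta D$, keep this $\nu$ and neglect the first summand. If $r<D/2$, take $t=\theta$ and neglect the second. The first two derivatives of the neglected summand, on vectors of length $O(M)$, tend to $0$ uniformly as $D\to\infty$. They are absorbed by $\eta$, after increasing $B$ by $o(1)$.
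\end{proof}

\subsection{Bending}

\begin{prop}\label{prop:bend}
One can choose $\theta$ and $K$ so that the following holds for all $R\geq K/\theta$. Let $\Phi=\sum_ef_e(\tau_e)$, with each $f_e$ admissible at a given point of $\N_R$, and suppose that $G=\max_eG_e\geq K\eta$. Assume that either
\begin{enumerate}[(a)]
\item $P$ is tree-like and four of the $f_e$ are active; or
\item $f_j=0$ for some $j$, and each other $f_e$ is zero or as in Lemma \ref{lem:examples}(a).
\end{enumerate}
Then some geodesic through the point, of speed in $[\frac12,1]$, has $\Phi'=0$ and $\Phi''\leq-G/K$.

In case (b) it has $|\tau_e'|\leq R$ for $e\neq j$. If in addition $P$ is tree-like and $f_e=0$ for all $e$ adjacent to $j$, then we can take $\re\tau_j'=0$.
\end{prop}
\begin{proof}
We first describe a \emph{balanced motion} in a set $I$ of tubes, at least three of which are active. Let $e_1\in I$ maximize $A_e$, and let $e_2$ maximize $B_e$ on $I\setminus\{e_1\}$. Let $j$ be an active tube in $I\setminus\{e_1,e_2\}$. In case (b) we use instead the given $j$, with $u_j=2iM_j$, and choose $e_1,e_2$ among the other tubes.

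Put $v_j=u_j$ and $v_{e_2}=\pm u_{e_2}/2$, with the sign making their contributions to $\Phi'$ opposite. The sum of these contributions has absolute value
$$|A_j-A_{e_2}/2|\leq\min(A_{e_1},B_{e_2}).$$
So it is cancelled by some $v_{e_1}=\sigma u_{e_1}$ with $|\sigma|\leq1$. By \eqref{eq:adm2}, the three tubes contribute to $\Phi''$ at most
\begin{equation}\label{eq:balanced}
-\tfrac14B_{e_2}+3C_2\theta^2B_{e_2}+C_2\sum_{e=e_1,e_2,j}(G_e+\eta).
\end{equation}
Fix $\theta$ with $C_2\theta^2<1/100$. Let $K_0$ be a large constant depending only on $S$, and form the balanced motion in $I=P$.

\emph{Case 1: $B_{e_2}\geq K_0G$.} Give all other tubes velocity $0$. By \eqref{eq:norm}, $1-C/R\leq\|v\|\leq1$. So for $K$ large, Proposition \ref{prop:ode} shows that the acceleration is in the range allowed in \eqref{eq:adm2}. We obtain $\Phi'=0$ and
$$\Phi''\leq-K_0G/8+2dC_2G\leq-G.$$

\emph{Case 2: $B_{e_2}<K_0G$.} Rename $e_1$ as $e_0$. By \eqref{eq:adm1},
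$$G_e+\eta\leq G':=(K_0+2)G/K\qquad(e\neq e_0).$$
In particular $G_{e_0}=G$. We will make $e_0$ a slow tube. Choose $\delta$ and $R_0$ from Proposition \ref{prop:slow} with $\eps=\theta/4$, and with $\delta$ much smaller than $\theta/C_2$.

In case (a), start from the balanced motion in a set of three active tubes other than $e_0$, and let $j$ be its tube moving at full speed. These three move parallel to their vectors $u_e$. In case (b), start from $|v_j|=2M_j$. Take $v_j$ positive real, or purely imaginary for the last assertion of the proposition. In both cases, the remaining tubes other than $e_0$ start at rest and will have positive real velocity.

Change each $|v_e|$ with $e\neq e_0,j$ by at most $R_1$, so that (S2) and (S3) hold for all $|v_{e_0}|\leq1$. This is possible with $R_1=O(R_0)$, since (S3) excludes a bounded number of slabs of width $O(R_0)$. Also let $|v_j|$ vary in $[2M_j,2M_j+C]$. For $K$ large, the tubes other than $e_0$ now contribute $O(R_1G')$ to $\Phi'$. At unit speed they contribute at most $O(R_1^2G')$ to $\Phi''$. For the balanced motion this holds because the first term in \eqref{eq:balanced} still dominates the second. For the other tubes it follows from \eqref{eq:adm1} and Proposition \ref{prop:ode}.

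Put $v_{e_0}=Z+Z'$. Here $Z$ has length $\delta$ and is tangent to the level curve of $f_{e_0}$, and $Z'$ is the normal vector which makes $\Phi'=0$. Thus $|Z'|=O(R_1G'/G)$, which tends to $0$ as $K\to\infty$. By \eqref{eq:norm} and continuity, some value of $|v_j|$ gives $\|v\|=1$.

Proposition \ref{prop:slow} now applies. We have $|\re\xi|\geq\theta$, because when $v_j$ is purely imaginary the tube $e_0$ is not adjacent to $j$. The component of $-2i\xi Z$ normal to the level curve has length $2\delta|\re\xi|$. We choose the sign of $Z$ so that this component points against the gradient. Then
$$\Phi''\leq G\bigl(-2\theta\delta+\theta\delta/4+2|Z'|+8C_2\delta^2\bigr)+O(R_1^2G').$$
For $K$ large, this is at most $-\theta\delta G\leq-G/K$.
\end{proof}

\subsection{Seeds}

Fix $\theta$ and $K$ as above, and assume $d\geq4$. Let $P$ be tree-like and let $E\subset P$ consist of four tubes. For centers $o_e$ with $\im o_e\geq3R$, consider
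$$\Phi(\tau)=\sum_{e\in E}f_D(\tau_e)+\sum_{e\notin E}|\tau_e-o_e|^2/R^2.$$
The set $\{\Phi\leq1\}$ is a compact subset of $\N_R$.

Where $\Phi=1$, one of the at most $2d$ elementary summands of $\Phi$ is at least $1/2d$. If it is a power of $M_e$, then $M_e=O(R)$. If it is an exponential, then its gradient is at least $1/2d$. If it is quadratic, then $|\tau_e-o_e|\geq R/\sqrt{2d}$. In every case $G\geq c/R$ for large $D$, with $c>0$ independent of $R$ and $D$.

We now fix $R$ so large that $c/R$ and $1/(\sqrt d\,R)$ both exceed $K\eta=4K^2/R^2$. By Proposition \ref{prop:bend}(a), there is $D_0$ such that for $D\geq D_0$ the function $\Phi$ bends wherever $\Phi=1$. For such $D$ we call $\{\Phi\leq1\}$ a \emph{seed} for $P$.

\begin{prop}\label{prop:seed}
An open convex set which contains a seed for $P$ contains the region $\N_M$ of $P$ for some $M$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:sweep} we may move the centers and increase $D$ at will. At a fixed point, the exponential terms tend to $0$ as $D\to\infty$. So the set contains every $\tau\in\N_{3R}$ with $\sum_{e\in E}(3R/M_e)^{\theta^2}<1$.
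\end{proof}

\subsection{Moving a ball}

A long range in one coordinate lets us move a ball in the others. Let $j\in P$ and $E\subset P\setminus\{j\}$, and fix a point $\tau^0$ in the coordinates outside $E$. We consider two situations, each with its \emph{windows} $\cW(N)$ in those coordinates.
\begin{enumerate}[(W1)]
\item $P$ is arbitrary and $E=P\setminus\{j\}$. The window is $M_j\geq e^{-N}\im\tau_j^0$.
\item $P$ is tree-like and no tube of $E$ is adjacent to $j$. The window is given by $M_j\geq e^{-N}\im\tau^0_j$, $|\re(\tau_j-\tau_j^0)|\leq N$, and $|\tau_e-\tau_e^0|\leq N$ for $e\notin E\cup\{j\}$.
\end{enumerate}
Let $\overline B(o,R)$ denote a closed Euclidean ball in $\CC^E$.

\begin{lem}\label{lem:move}
For every compact set $F\subset\{\im\tau\geq3R\}^E$ there is $N$, independent of $\tau^0$, with the following property. If $o\in F$ and a convex set contains $\overline B(o,R)\times\cW(N)\subset\N_R$, then it contains $F\times\cW(R)$.
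\end{lem}
\begin{proof}
Let $\Phi=\sum_{e\in E}|\tau_e-o_e|^2/R^2$. Where $1\leq\Phi\leq2$, Proposition \ref{prop:bend}(b) gives a geodesic with $\Phi'=0$ and $\Phi''$ bounded above by a negative constant. In situation (W2) we take $\re\tau_j'=0$. By Proposition \ref{prop:ode}, for a definite time $\Phi'''$ is bounded, and the quantities defining the window change by a bounded amount.

So there are constants $\rho,C>0$ such that every point of $\overline B(o,R+\rho)\times\cW(N-C)$ lies on a geodesic segment with ends in $\overline B(o,R)\times\cW(N)$. We can therefore move the center by $\rho$ at the cost of decreasing $N$ by $C$. The number of steps needed to reach any point of $F$ depends only on $F$.
\end{proof}

\section{Filling the space}\label{sec:fill}

The goal of this section is the following statement.

\begin{prop}\label{prop:fill}
If $d\geq5$, then the only open convex set $\cC$ containing a seed is $\T$.
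\end{prop}

For a curve $\alpha$, consider the stratum of the augmented Teichm\"uller space where exactly $\alpha$ is pinched. Let $\cA_\alpha$ be the open set of points of this stratum having a neighborhood whose smooth surfaces all lie in $\cC$. For a pants decomposition $P\ni\alpha$, call $(P,\alpha)$ \emph{full} if $\cA_\alpha$ contains all points with $M_e>3R$ for $e\neq\alpha$. By Lemma \ref{lem:move} in situation (W1), it suffices that $\cA_\alpha$ contain one closed ball of radius $R$ centered at such a point.

\subsection{Changing one curve}

\begin{lem}\label{lem:cross}
If $(P,\alpha)$ is full, then $(P',\alpha)$ is full for every $P'\ni\alpha$.
\end{lem}
\begin{proof}
The pants graph of each component of $S\setminus\alpha$ is connected \cite{HLS}. So we may assume that $P'$ differs from $P$ in a single curve $\beta\neq\alpha$. Let $Y$ be the component of the complement of $P\setminus\{\beta\}$ which contains $\beta$. It is a four-holed sphere or a one-holed torus. Identify $\T(Y)$ with the stratum where $P\setminus\{\beta\}$ is pinched.

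Let $\cB\subset\T(Y)$ be the set of points having a neighborhood whose intersection with the stratum of $\alpha$ lies in $\cA_\alpha$. It is open, and it is non-empty since $(P,\alpha)$ is full. It suffices to prove that $\cB=\T(Y)$. Indeed, by compactness $\cA_\alpha$ then contains a ball of radius $R$ in the coordinates of $P'$.

Since $d>3$, some curve of $P$ bounds $Y$ on one side only. If $Y$ is a sphere, place the corresponding puncture at $\infty$ and the others at $0,1,1/\lambda$. If $Y$ is a torus, do the same on its quotient by the elliptic involution. Then $\log\lambda$ is a local coordinate on $\T(Y)$. The model \eqref{eq:model} defines a differential on $Y$ with one double pole. It extends to the nodal surface, by matching the residue on the adjacent pair of pants. It then extends continuously to all nearby surfaces.

Let $\gamma(s)$ be the geodesic of $\HH$ with $\gamma(0)=i$ and $\gamma'(0)=2$. Let $y(s)\in\T(Y)$ be the corresponding deformation of the model. We claim that if $y(s)$ and $y(-s)$ are in $\cB$, then so is $y(0)$.

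If not, there are points $X_k\to y(0)$ in the stratum of $\alpha$, and smooth surfaces $X_{k,m}\notin\cC$ which tend to $X_k$ as $m\to\infty$. Deform $X_{k,m}$ by $\gamma(\pm s)$, using the extended differential, to get $X_{k,m}^\pm$. By compactness of quasiconformal maps, these subconverge as $m\to\infty$ to points $X_k^\pm$ in the stratum of $\alpha$. The Beltrami coefficients converge on $Y$, and the other components are thrice-punctured spheres, so $X_k^\pm\to y(\pm s)$. Thus $X_k^\pm\in\cA_\alpha$ for large $k$, and both $X_{k,m}^\pm$ are in $\cC$ for suitable $m$. Since $X_{k,m}$ lies between them, this is a contradiction.

Suppose now that $\cB\neq\T(Y)$. Take a small round open disk in $\cB$, in the coordinate $\log\lambda$, whose boundary contains a point $y(0)\notin\cB$. By Lemma \ref{lem:model}, for every small $Z$ there is a model path through that point with velocity $2Z$ and acceleration $-4iZ+o(Z)$. Take $Z$ tangent to the circle, with $-iZ$ pointing inward. For small $Z$, the inward acceleration exceeds the curvature of the circle times $|2Z|^2$. So $y(\pm s)$ lie in the disk for small $s>0$, contrary to the claim.
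\end{proof}

\subsection{Reaching every curve}

\begin{proof}[Proof of Proposition \ref{prop:fill}]
Call $\alpha$ \emph{good} if $(P,\alpha)$ is full for every $P\ni\alpha$. If $\cC$ contains a seed for $P$, then all curves of $P$ are good, by Proposition \ref{prop:seed} and Lemma \ref{lem:cross}. Conversely, suppose that a tree-like $P$ contains a good curve $\alpha$. Then $\cC$ contains a seed for $P$: choose $E\subset P\setminus\{\alpha\}$, fix $D$ and the other centers with $\im o_e>4R$, and take $\im o_\alpha$ large.

Two disjoint curves belong to a common tree-like decomposition, unless both are non-separating and their union separates. In that case some separating curve is disjoint from both. As the curve graph is connected, every curve is good. Hence $\cC$ contains a region $\N_M$ for every tree-like $P$.

Consider a geodesic whose two foliations are tree-like pants decompositions with positive weights. Both of its ends enter such regions, so it lies in $\cC$. These foliations are dense, because every mapping class group orbit of projective measured foliations is dense \cite{FLP}. A quadratic differential depends homeomorphically on its pair of foliations, and these pairs form an open set \cite{GM}. So $\cC$ is dense, and Lemma \ref{lem:convex}(b) applies.
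\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Take an increasing sequence of finite sets with dense union. By Lemma \ref{lem:convex}, the interior of the hull of one of them is an open convex set containing a seed. Apply Proposition \ref{prop:seed} if $d=4$ and Proposition \ref{prop:fill} if $d\geq5$.
\end{proof}

\section{Three points}\label{sec:three}

\subsection{A vertex at infinity}

Let $x,y\in\T$, and let $z_m$ be the point at distance $m$ on the $\alpha$-ray from $x$. Let $\cC(x,y)$ be the set of limits of sequences $p_m$, with $p_m$ in the convex hull of $\{x,y,z_m\}$. It is convex.

\begin{lem}\label{lem:ideal}
The set $\cC(x,y)$ contains the $\alpha$-ray from each of its points.
\end{lem}
\begin{proof}
Write $\el$ for extremal length. By \cite[Section 3]{FBR}, the horoball $\{\el(\alpha,\cdot)<\el(\alpha,x)\}$ is the union of the open balls of radius $m$ about $z_m$. Applying this at every base point on the line through $x$ and $z_m$ gives
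$$\operatorname{dist}(p,z_m)-m\longrightarrow\tfrac12\log\bigl(\el(\alpha,p)/\el(\alpha,x)\bigr),$$
locally uniformly in $p$. So if $p_m\to p$, then $\el(\alpha,\cdot)$ decays exactly like $e^{-2s}$ along any limit of the segments $[p_m,z_m]$. By the equality case of Kerckhoff's formula \cite{Kerckhoff}, that limit is the $\alpha$-ray from $p$.
\end{proof}

By Lemma \ref{lem:convex} and Proposition \ref{prop:fill}, Theorem \ref{thm:three} will follow once we find a seed in the interior of some $\cC(x,y)$.

\subsection{The other two vertices}

Assume $d\geq6$. Choose a tree-like $P$ with a tube $\alpha$ adjacent to only one other tube. We can take a loop if $g>0$, and the end of a chain if $g=0$. Let $E$ consist of four further tubes, none adjacent to $\alpha$.

For a large integer $k$, let $F_k\subset\CC^E$ be given by $M_e\geq3R$ and $|\tau_e|\leq2k^2$. It contains the projection of a seed to $\CC^E$. Let $N_k\geq k$ be the number given by Lemma \ref{lem:move} for $F_k$, in situation (W2) with $j=\alpha$. Define scales
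$$\kappa_e=k\quad(e\in E),\qquad \kappa_e=kN_k\quad(e\notin E),$$
and rescaled coordinates
$$\Pi(\tau)=\left(\Bigl(\frac{\tau_e-i\kappa_e^2}{\kappa_e}\Bigr)_{e\neq\alpha},\ \frac{\re\tau_\alpha}{\kappa_\alpha}\right)\in\CC^{d-1}\times\RR.$$
A point is determined by $\Pi$ and $M_\alpha$.

Coordinatewise squaring is ergodic on the unit torus in $\CC^{d-1}$. Fix a point $\zeta$ with dense orbit. Let $x_k$ and $y_k$ be the points with $M_\alpha=\kappa_\alpha^2$ and
$$\Pi(x_k)=(0,0),\qquad \Pi(y_k)=(i\zeta,1).$$
Let $\cC_k$ be the part of $\cC(x_k,y_k)\cap\N_R$ where $M_\alpha\geq\kappa_\alpha^2/2$. Along a subsequence, the sets $\Pi(\cC_k)$ converge in the sense of Kuratowski to a closed set $U$.

The next lemma uses the idea, familiar from generic Riemannian manifolds \cite{LP}, that the acceleration of geodesics forces a convex set to have interior.

\begin{lem}\label{lem:interior}
There is a ball $B\subset\CC^{d-1}\times\RR$ such that, for all large $k$ in the subsequence, $\cC_k$ contains $\{\Pi\in B,\ M_\alpha\geq h_k\}$ for some $h_k$.
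\end{lem}
\begin{proof}
Take two sequences of points of $\cC_k$ whose images under $\Pi$ converge to $p$ and $p'$. Fix a small $T>0$. By Lemmas \ref{lem:ideal} and \ref{lem:ray}, we can slide the points along $\alpha$-rays, changing $\Pi$ by $o(1)$, until their coordinates $M_\alpha$ are $h$ and $e^{2T}h$. By \eqref{eq:norm}, the geodesic between them has length $T+o(1)$. By Proposition \ref{prop:ode}, $\tau_\alpha/h$ converges along it in $C^1$ to $s\mapsto ie^{2s}$.

Note that $\re\Gamma(v)=4\re v\,\im v/|v|$. Dividing the estimate of Proposition \ref{prop:ode} by the scales, we find that $\Pi$ subconverges along the geodesic to a solution of
$$\psi''=\widehat\Gamma(\psi'),\qquad \widehat\Gamma\bigl((v_e),w\bigr)=\bigl((\Gamma(v_e)),4w\bigr),$$
which goes from $p$ to $p'$ in time $T$. The velocities stay bounded because $\widehat\Gamma$ is Lipschitz and $T$ is small. This solution lies in $U$ and satisfies
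\begin{equation}\label{eq:straight}
T\psi'=p'-p+O(T|p'-p|).
\end{equation}
Letting $T\to0$ shows that $U$ is convex in the Euclidean sense.

Let $V$ be the real vector space parallel to the affine span of $U$. Since $\psi''\in V$, equation \eqref{eq:straight} gives $\widehat\Gamma(p'-p)\in V$. Every vector of $V$ is a positive multiple of such a difference, so $\widehat\Gamma(V)\subset V$. Now $V$ contains $\pm(i\zeta,1)$, hence $(2i\zeta^2,\pm4)$, hence $(0,1)$. By induction it contains $(i\zeta^{2^m},0)$ for all $m$. By the choice of $\zeta$, the space $V$ is everything. Thus $U$ contains a simplex of full dimension.

Approximate the vertices of this simplex by points of $\cC_k$ and cone them off one at a time. Before each coning, slide the part already constructed to a common height $M_\alpha=h$, and slide the new vertex to height $e^{2T}h$. By \eqref{eq:straight}, we obtain a continuous map from the simplex to $\cC_k$ whose composition with $\Pi$ is within $O(T)+o(1)$ of the identity. This remains true after sliding to any sufficiently large common height. For small $T$ and large $k$, by degree, the image at each such height covers a fixed ball $B$.
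\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:three}]
In the coordinate $\tau_e$, the set given by Lemma \ref{lem:interior} has width comparable to $\kappa_e$. For large $k$, this is much greater than $R$ if $e\in E$, and much greater than $N_k$ otherwise. So the interior of $\cC(x_k,y_k)$ contains a set $\overline B(o,R)\times\cW(N_k)\subset\N_{3R}$ with $o\in F_k$. By Lemma \ref{lem:move} it contains $F_k\times\cW(R)$, and therefore a seed.

By Lemma \ref{lem:convex}(c), this seed lies in the interior of the convex hull of $\{x_k,y_k,z_m\}$ for large $m$. By Proposition \ref{prop:fill}, that hull is $\T$.
\end{proof}

\end{document}
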